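# Lehmer's problem over torsion fields and the effective Bogomolov problem for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove David's relative Lehmer conjecture for every abelian variety that has one place of potentially supersingular reduction. This includes all powers of all elliptic curves over $\mathbf Q$. To our knowledge, the conjecture was previously known only for abelian varieties with complex multiplication. We also prove the effective Bogomolov conjecture, up to a power of a logarithm, for every abelian variety over $\overline{\mathbf Q}$, with no hypothesis on its reductions.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$. Let $\mathcal L$ be a symmetric ample line bundle on $A$, with Néron–Tate height $\hat h$. A *torsion coset* is a translate of an abelian subvariety by a torsion point. David conjectured (see [Ra, Conj. 1.3]) that every $P\in A(\overline{\mathbf Q})$ lying in no proper torsion coset satisfies
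$$\hat h(P)\ge c(A,\mathcal L,\varepsilon)\,[K(A_{\rm tors},P):K(A_{\rm tors})]^{-1/g-\varepsilon}.$$
Division points show that the exponent $1/g$ is optimal.

### Previous results

With complex multiplication (CM), the optimal exponent is known, with only a logarithmic loss. For the degree over $K$ this is due to Laurent [La] and David–Hindry [DH]. The relative statement is due to Ratazzi [Ra] for elliptic curves and to Carrizosa [Ca] in general.

Without CM much less was known.

- For the degree over $K$, the general exponent is Masser's $2g+1+\varepsilon$ (see [GR]). Mello [Me] recently obtained the exponent $1+o(1)$ for elliptic curves with a supersingular prime, and for their products.
- Over infinite fields, the known results concern points of degree one. Baker–Silverman [BS] treat $A(K^{\rm ab})$, and Habegger [Ha] treats $E(\mathbf Q(E_{\rm tors}))$ for elliptic curves $E/\mathbf Q$.

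The geometric counterpart is the effective Bogomolov problem. David–Philippon [DP] proved a lower bound polynomial in the degree. The optimal exponent was obtained by Amoroso–David [AD] for tori. Galateau [Ga] obtained it for abelian varieties under a hypothesis on their reductions, which would follow from Serre's conjecture on ordinary primes.

### New results

Let $V\subsetneq A$ be an irreducible subvariety over $\overline{\mathbf Q}$, possibly a point. Its essential minimum $\mu(V)$ is the infimum of those $h$ for which the points of height at most $h$ are Zariski dense in $V$. For a field $K\subset F\subset\overline{\mathbf Q}$, put
$$\omega_F(V)=\min_Y\,(\deg Y)^{1/\operatorname{codim}Y},$$
where $Y$ runs over the $F$-irreducible proper subvarieties of $A$ containing $V$.

**Theorem A.** *Suppose that $A$ has potentially good supersingular reduction at some finite place. Let $F=K^{\rm ab}(A_{\rm tors})$. For every $\varepsilon>0$ there is $c=c(A,K,\mathcal L,\varepsilon)>0$ with the following property. If*
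$$\mu(V)<c\,\omega_F(V)^{-1-\varepsilon},$$
*then $V$ lies in a proper torsion coset $T$ with $(\deg T)^{1/\operatorname{codim}T}\le c^{-1}\omega_F(V)^{1+\varepsilon}$.*

**Corollary.** *For such $A$, let $P\in A(\overline{\mathbf Q})$ be non-torsion, and let $g_0$ be the dimension of the smallest algebraic subgroup containing $P$. Then*
$$\hat h(P)\ge c(A,K,\mathcal L,\varepsilon)\,[F(P):F]^{-1/g_0-\varepsilon}.$$
*In particular, David's conjecture holds for $A$.*

By Elkies [El], the hypothesis holds for $E^g$ whenever $\mathbf Q(j(E))$ has a real embedding. Thus every elliptic curve $E/\mathbf Q$ satisfies, over every number field $K$,
$$\hat h(P)\gg_{E,K,\varepsilon}[K^{\rm ab}(E_{\rm tors},P):K^{\rm ab}(E_{\rm tors})]^{-1-\varepsilon}\qquad(P\notin E_{\rm tors}).$$
This also proves [Ra, Conj. 1.4] up to $\varepsilon$ for these curves. The hypothesis holds as well for all CM abelian varieties, and for the Jacobian of any curve that reduces to a supersingular curve at one prime. We do not know how to remove it from Theorem A. The next theorem needs no such hypothesis.

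**Theorem B.** *Let $A$ be any abelian variety over $\overline{\mathbf Q}$. There are $c,\kappa>0$, depending only on $(A,\mathcal L)$, with the following property. Put $\omega=\omega_{\overline{\mathbf Q}}(V)$. If*
$$\mu(V)<\frac{c}{\omega(\log3\omega)^\kappa},$$
*then $V$ lies in a translate of a proper abelian subvariety $B$ with $(\deg B)^{1/\operatorname{codim}B}\le c^{-1}\omega(\log 3\omega)^\kappa$.*

### Method

We evaluate sections of $\mathcal L^L$ at small points. By the product formula, the rank of the resulting matrix cannot drop much modulo $p^n$ (§3). The factorization of $[p]$ through Frobenius forces such a drop, whatever the reduction type, unless the small points lie along cosets (§4). For cosets we produce a drop at one fixed prime, from Frobenius or from ramification (§§5–7). Without CM, torsion-valued Galois cocycles obstruct the ramified argument. We remove them by passing to a random tuple of conjugates in $A^k$, modulo diagonals.

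Several ideas are borrowed. The comparison of Hilbert functions is in the spirit of Amoroso–Viada [AV]. The division into little and much ramification goes back to [AZ] and [Ra]. The centrality of a supersingular Frobenius is Habegger's idea [Ha]. Mello [Me] deepens congruences at one prime by iterating $[p]$. Small spanning sets built from iterates appear in Looper's work [Lo].

### Conventions

We may replace $\mathcal L$ by a power. We may also enlarge $K$, since this strengthens Theorem A. So we assume that $\mathcal L$ is the fourth power of a symmetric ample bundle over $K$, and that all abelian subvarieties of all powers of $A$ are defined over $K$. Then $\mathcal L$ embeds $A$ in some $\mathbf P^N$, and it is normally generated on $A$ and on every good reduction [Mu].

The parameters $L,\delta$ are integers $\ge\deg A$. Implied constants depend only on $(A,K,\mathcal L)$ unless stated otherwise. Sections 2–5 apply to any $A$, and in particular to $(A^k,\mathcal L^{\boxtimes k})$.

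## 2. Hilbert functions

For a closed set $X\subset A$ with geometric components $X_i$, put
$$\langle X\rangle_L=\sum_i\deg(X_i)L^{\dim X_i}.$$
For $S\subset A(\overline{\mathbf Q})$, let $H_S(L)$ be the codimension in $H^0(A,\mathcal L^L)$ of the sections vanishing on $S$.

Let $\operatorname{cl}_L(S)$ be the common zero set of all sections vanishing on $S$ of all bundles $\mathcal L^L\otimes\mathcal P$, with $\mathcal P\in\operatorname{Pic}^0(A)$. This closure operation commutes with translations and with $\operatorname{Gal}(\overline{\mathbf Q}/K)$. Each $\mathcal L\otimes\mathcal P$ is globally generated. Hence $\operatorname{cl}_L(S)$ is cut out by sections of $\mathcal L^{L+1}$, and it contains $\operatorname{cl}_{L+1}(S)$.

**Lemma 2.1.** *We have $H_X(L)\ll\langle X\rangle_L$ and $\langle\operatorname{cl}_L(S)\rangle_L\ll H_S(L)$.*

*Proof.* The first bound follows from Chardin's inequality $H_X(L)\le\deg X\binom{L+d}{d}$ for irreducible $X$ of dimension $d$ [Ch].

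For the second, we claim that a space $W$ of complex forms of degree $L$ on $\mathbf P^N$, of codimension $h$, has at most $(N+1)!\,h$ isolated base points.

Under a generic diagonal one-parameter subgroup, $W$ degenerates to a space spanned by monomials. Their exponent set $E$ omits $h$ lattice points of the $L$-fold standard simplex. The standard triangulation of this simplex has $L^N$ unimodular simplices, at most $(N+1)!$ of which meet at any vertex. So
$$m:=N!\operatorname{vol}(\operatorname{conv}E)\ge L^N-(N+1)!\,h.$$
By Kushnirenko's theorem [Ku], $N$ general polynomials supported on $E$ have $m$ simple common zeros in the torus. Simple zeros persist under deformation. So $N$ general members of $W$ have at least $m$ isolated common zeros outside the base locus. They have only finitely many common zeros there, so each isolated base point is also an isolated common zero. Bézout's inequality proves the claim.

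Now add $d$ general forms of degree $L$ to $W$. Each $d$-dimensional component $X_i$ of the original base locus gives $\deg(X_i)L^d$ isolated base points, and the codimension does not increase. So the zero set $X^\circ$ of the degree $L$ forms vanishing on $S$ satisfies $\langle X^\circ\rangle_L\ll H_S(L)$.

Finally, $X=\operatorname{cl}_L(S)\subset X^\circ$ is cut out in degree $L+1$. Applying the last bound to $X$ in that degree gives
$$\langle X\rangle_{L+1}\ll H_X(L+1)\ll\langle X^\circ\rangle_{L+1}\ll H_S(L).\qquad\square$$

Call an equidimensional closed set $Y$ **$\delta$-isolated** if each of its components is a component of $\operatorname{cl}_\delta(Y)$. Then $H_Y(\delta)\gg\langle Y\rangle_\delta$. The property passes to unions of components, translates and conjugates. It also passes to products, because $\operatorname{cl}_\delta(\prod Y_i)\subset\prod\operatorname{cl}_\delta(Y_i)$.

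An **$R$-transform** of $Y$ is a set $\sigma([m]Y+\tau)$, with $\sigma\in\operatorname{Gal}(\overline{\mathbf Q}/K)$, $1\le m\le R$ and $\tau$ torsion.

**Lemma 2.2.** *There is an integer constant $C_1$ with the following property. Let $Y$ be $\delta$-isolated, and let $U$ be a union of at most $R$ of its $R$-transforms. Then $H_U(L)\gg\langle U\rangle_L$ for $L\ge C_1R^{4g+1}\delta$.*

*Proof.* Let $Y'$ be the union of the components of $\operatorname{cl}_L(U)$ of dimension greater than $\dim Y$. Lemma 2.1 gives $\langle Y'\rangle_L\ll\langle U\rangle_L$, so $\langle Y'\rangle_\delta\ll(\delta/L)\langle U\rangle_\delta$.

For each of the maps $f$ defining the transforms, let $Y_f$ be the union of the components of $Y$ that $f$ sends into $Y'$. It is $\delta$-isolated, so
$$\langle Y_f\rangle_\delta\ll H_{Y_f}(\delta)\ll\langle f^{-1}Y'\rangle_\delta\le R^{2g}\langle Y'\rangle_\delta.$$
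Also $\deg f(Y_f)\le R^{2g}\deg Y_f$. So the components of $U$ inside $Y'$ have total degree $\ll R^{4g+1}(\delta/L)\deg U$. This is at most $\frac12\deg U$ if $C_1$ is large. The other components of $U$ are components of $\operatorname{cl}_L(U)$, and Lemma 2.1 concludes. $\square$

## 3. A determinant inequality

Let $v\mid p$ be a place of good reduction. Let $O$ be the valuation ring of $\mathbf C_p$, with maximal ideal $\mathfrak m$ and $\operatorname{val}(p)=1$. Fix $\iota_0:\overline{\mathbf Q}\to\mathbf C_p$ inducing $v$. A *random embedding* is $\iota=\iota_0\sigma$, with $\sigma$ Haar-distributed in $\operatorname{Gal}(\overline{\mathbf Q}/K)$. All events considered below are locally constant in $\sigma$. Let $\mathcal A/O$ be the abelian scheme given by $A$.

Let $\mathcal N$ be an ample bundle on an abelian scheme over $O$, and $S$ a finite set of $O$-points. Define $\rho(S,\mathcal N,n)$ to be the minimal number of generators of the image of
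$$H^0(\mathcal N)\longrightarrow\bigoplus_{x\in S}x^*\mathcal N/p^n.$$
This is the number of elementary divisors of the evaluation matrix that have valuation less than $n$. For infinite $S$, take the maximum over finite subsets. Write $\rho_\iota(S,L,n)=\rho(\iota S,\mathcal L^L,n)$.

Over $O$, a finitely generated submodule of a module with $r$ generators has at most $r$ generators. Multiplying by a section that is a unit on a given finite set, we get
$$\rho(S,\mathcal N,n)\le\rho(S,\mathcal N\otimes\mathcal N',n)\quad\text{if $\mathcal N'$ is globally generated.}\tag{1}$$

**Proposition 3.1.** *Let $S$ be a nonempty set of points of height at most $1/L$. Suppose we are given subsets $S_\iota\subset S$ such that each point of $S$ lies in $S_\iota$ with probability at least $\theta>0$. Suppose also that $\rho_\iota(S_\iota,L,n)\le H_S(L)/Q$ for all $\iota$. Then*
$$Q\ll\theta^{-1}\Big(1+\frac{\log L}{\theta n}\Big)^N.$$
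*The implied constant is independent of $v$.*

*Proof.* Put $H=H_S(L)$, and replace $S$ by $H$ of its points that impose independent conditions.

*Small sections.* Give $\mathcal L$ its canonical metrics. For these, $[2]^*\mathcal L\simeq\mathcal L^4$ is an isometry, and at good places they are the model metrics. The ring $\mathcal R=\bigoplus_m H^0(A,\mathcal L^m)$ is a finite module over $[2]^*\mathcal R$. Choose homogeneous generators $s_i$ of norm at most $1$ at all finite places. By iteration, $\mathcal R_L$ is spanned by products $\prod_j[2^j]^*s_{i_j}$ with $O(\log L)$ factors. These have norm at most $1$ at finite places and at most $L^{O(1)}$ at infinite places.

Choose $H$ such sections whose evaluation determinant $\Delta$ on $S$ is nonzero. Since $H\ll L^g$ and $L\hat h\le1$ on $S$, the product formula gives
$$\mathbf E_\iota\operatorname{val}(\iota\Delta)\ll H\log L.\tag{2}$$

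*Amplification.* We claim that for each integer $w\ge1$,
$$\rho_\iota(S_\iota,L,wn)\le w^N\rho_\iota(S_\iota,L,n).\tag{3}$$
Take an $O$-basis $x_0,\dots,x_N$ of $H^0(\mathcal A,\mathcal L)$, and represent points by primitive vectors. Let $I_n\subset\overline{\mathbf F}_p[x_0,\dots,x_N]$ be the reduction of the homogeneous ideal of forms whose values on $\iota S_\iota$ lie in $p^nO$. By normal generation, $\rho_\iota(S_\iota,\cdot,n)$ is the Hilbert function of the quotient by $I_n$. It is nondecreasing by (1). Moreover $I_{wn}\supset I_n^w$.

Fix a monomial order, and call a monomial standard for an ideal if it is not a leading monomial of that ideal. If $x^{wa+b}$, with $0\le b_i<w$, is standard for $I_{wn}$, then $x^a$ is standard for $I_n$. There are $w^N$ vectors $b$ with $|b|\equiv L\pmod w$. This proves (3).

*Conclusion.* We may assume $\theta Q\ge2$. Take $w=\lfloor(\theta Q/2)^{1/N}\rfloor$. By (3) and Laplace expansion along the rows indexed by $S_\iota$,
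$$\operatorname{val}(\iota\Delta)\ge wn\,(|S_\iota|-\theta H/2).$$
The right side has expectation at least $wn\theta H/2$. Now (2) gives $w\ll\log L/(\theta n)$. $\square$

## 4. Small points lie along cosets

An abelian subvariety $B$ has a complement $B'$ such that addition $\alpha_B:B\times B'\to A$ is an isogeny, with $\alpha_B^*\mathcal L\simeq\mathcal L|_B\boxtimes\mathcal L|_{B'}$ and $\deg\alpha_B\le(\deg B)^2$ [BL, §5.3].

**Lemma 4.1.** *Let $Y$ be a closed set stable under $B$, and let $b=\dim B$. Let $v\mid p$ be a good place with $p\nmid2\deg\alpha_B$. Then for every $\iota$,*
$$\rho_\iota([p]Y,L,1)\ll p^{-b}\langle Y\rangle_{pL}.$$

*Proof.* Write $H(S,\mathcal N)$ for the number of conditions that $S$ imposes on sections of $\mathcal N$ in characteristic zero. We first show that, for a symmetric ample $\mathcal N$ on any abelian scheme over $O$,
$$\rho([p]S,\mathcal N,1)\le H(S,\mathcal N^p).\tag{4}$$
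Over $O/p$, factor $[p]=\mathrm{Ver}\circ\mathrm{Fr}$ into the relative Frobenius and the Verschiebung. The bundle $\mathcal E=\mathrm{Ver}^*\mathcal N\otimes(\mathcal N^{(p)})^{-p}$ is symmetric, and $\mathrm{Fr}^*\mathcal E$ is trivial. Hence $\mathcal E^{p^2}\simeq[p]^*\mathcal E$ is trivial. So $\mathcal E$ lies in $\operatorname{Pic}^0$, and by symmetry $\mathcal E^2$ is trivial. As $p$ is odd, $\mathcal E$ is trivial.

It follows that for $s\in H^0(\mathcal N)$, the section $[p]^*s$ is, modulo $p$, a linear combination of the $p$-th powers of any $O$-basis of $H^0(\mathcal N^p)$. We can choose a basis in which all but $H(S,\mathcal N^p)$ members vanish on $S$. This proves (4).

Now suppress $\iota$, and put $\mathcal N=\mathcal L^{L+1}$ and $\alpha=\alpha_B$. We have $\alpha^{-1}Y=B\times Y'$ for some $Y'\subset B'$. Since $p\nmid\deg\alpha$, also $\alpha^{-1}[p]Y=B\times[p]Y'$. Over $O$ we have $\alpha_*\mathcal O=\bigoplus_\chi\mathcal P_\chi$, where $\chi$ runs over the characters of $\ker\alpha$ and $\mathcal P_\chi\in\operatorname{Pic}^0$. Evaluation maps on full preimages split accordingly. For finite $S\subset[p]Y$, applying (4) on $B'$ gives
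$$\begin{aligned}\sum_\chi\rho(S,\mathcal N\otimes\mathcal P_\chi,1)&=\rho(\alpha^{-1}S,\alpha^*\mathcal N,1)\le h^0(B,\mathcal N)\,H(Y',\mathcal N^p|_{B'})\\&=p^{-b}H(B\times Y',\alpha^*\mathcal N^p)=p^{-b}\sum_\chi H(Y,\mathcal N^p\otimes\mathcal P_\chi).\end{aligned}$$
By (1), each term of the first sum is at least $\rho(S,\mathcal L^L,1)$. Each term of the last sum is at most $H_Y(p(L+1)+1)\ll\langle Y\rangle_{pL}$. $\square$

**Proposition 4.2.** *There is a constant $\kappa$ such that the following holds for all sufficiently large $\delta_0$. Put $\delta_1=\delta_0(\log\delta_0)^\kappa$. Let $K(A_{\rm tors})\subset F\subset\overline{\mathbf Q}$, and let $M\subset A$ be a finite subgroup, acting by translations. Let $X$ be a closed set whose components are permuted transitively by $\mathcal G=\operatorname{Gal}(\overline{\mathbf Q}/F)\times M$. Suppose that the points of height at most $1/\delta_1$ are dense in $X$.*

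*Then there are an abelian subvariety $B$ and $\delta\in[\delta_0,\delta_1]$ such that $Y=X+B$ is a $\delta$-isolated finite union of cosets of $B$, and $\langle Y\rangle_\delta\ll H_X(\delta)$. All constants are independent of $F$, $M$ and $X$.*

*Proof.* Put $x=(\log\delta_0)^{N+2}$ and $R=\lceil x^{4g+4}\rceil$. Choose $\kappa$ so that $\delta_0R^{g+1}\le\delta_1$.

Fix a component $X_0$ of $X$. For $0\le i\le g+1$, consider the largest dimension of a component of $\operatorname{cl}_{\delta_0R^i}(X)$ containing $X_0$. This is nonincreasing in $i$, so it takes the same value $d$ at two consecutive parameters $\delta$ and $\delta R$. Let $Y$ be the $\mathcal G$-orbit of a $d$-dimensional component of $\operatorname{cl}_{\delta R}(X)$ containing $X_0$. Then
$$X\subset Y\subset\operatorname{cl}_{\delta R}(X),$$
and the components of $Y$ are components of $\operatorname{cl}_\delta(X)=\operatorname{cl}_\delta(Y)$. Thus $Y$ is $\delta$-isolated, and $\langle Y\rangle_\delta\ll H_X(\delta)\ll\delta^g$.

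Let $B$ be the identity component of $\operatorname{Stab}(Y)$, and let $b=\dim B$. It remains to prove that $d=b$.

The group $\operatorname{Stab}(Y)=\bigcap_{y\in Y}(Y-y)$ is cut out by forms of degree at most $\deg Y$. By Bézout, its degree is $\delta^{O(1)}$. So the integer $2\,|\operatorname{Stab}(Y)/B|\deg\alpha_B$ is $\delta^{O(1)}$. By Chebyshev's estimates there is a prime $p\in[x,2x]$ of good reduction that does not divide it.

Suppose that $\tau\in A[p]$ translates some component of $Y$ into $Y$. Translation by $\tau$ commutes with $\mathcal G$, so $\tau$ stabilizes $Y$, and hence $\tau\in B$. Therefore $Y\to[p]Y$ has generic degree $p^{2b}$, and
$$\deg[p]Y=p^{2(d-b)}\deg Y.$$

Put $L=C_1p^{4g+1}\delta$, so that $p^2L\le\delta R\le\delta_1$. Let $S$ be the given dense set of small points of $X$. If a section of $\mathcal L^L$ vanishes on $[p]S$, its pullback by $[p]$ vanishes on $X$, and hence on $Y$. By Lemma 2.2,
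$$H_{[p]S}(L)=H_{[p]Y}(L)\gg p^{2(d-b)}\langle Y\rangle_L.$$
By Lemma 4.1, $\rho_\iota([p]S,L,1)\ll p^{d-b}\langle Y\rangle_L$ for all $\iota$. The points of $[p]S$ have height at most $1/L$. Proposition 3.1 now gives $p^{d-b}\ll(\log\delta_0)^N$. Since $p\ge(\log\delta_0)^{N+2}$, this forces $d=b$. $\square$

**Proof of Theorem B.** Let $F\supset K(A_{\rm tors})$, and let $X$ be the union of the $F$-conjugates of $V$. Take $\delta_0=\lceil C\omega_F(V)\rceil$ with $C$ a large constant. For $\delta\ge\delta_0$, Lemma 2.1 gives $H_X(\delta)\ll\delta^g/C$. If $\mu(V)<1/\delta_1$, Proposition 4.2 with $M=0$ gives $\delta\in[\delta_0,\delta_1]$ and a $\delta$-isolated union of cosets $Y=X+B$ with $\langle Y\rangle_\delta<\delta^g$. Thus
$$B\ne A,\qquad \deg B\le\delta^{\operatorname{codim}B},\qquad V\text{ lies in a coset of }B.\tag{5}$$
Taking $F=\overline{\mathbf Q}$ proves Theorem B. $\square$

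## 5. Congruences modulo $p^n$

From now on the good place $v\mid p$ is fixed.

Let $\mathcal A'/O$ be an abelian scheme. We say that $\Sigma\subset\mathcal A'(O)$ has **length at most $\lambda$ modulo $p^n$** if there is a finite free $O/p^n$-scheme $T$ of rank at most $\lambda$, with a morphism $T\to\mathcal A'$ through which every point of $\Sigma$ factors modulo $p^n$. Length is subadditive under unions.

**Proposition 5.1.** *Let $\varepsilon,\theta\in(0,1]$. There is an integer $Q_0=Q_0(A,\varepsilon,\theta)$ such that, for every integer $C\ge1$, the following conditions are incompatible once $\delta$ is large in terms of these data. Here*
$$n=\Big\lfloor\frac{\varepsilon\log\delta}{16g(4g+3)\log p}\Big\rfloor,\qquad R=Cp^{8gn}.$$

1. *$Y$ is a $\delta$-isolated finite union of cosets of an abelian subvariety $B$, each containing a point of height at most $\delta^{-1-\varepsilon}$.*
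2. *$A'$ is a quotient of $A/B$ by a finite subgroup, and $\Sigma\subset A'(\overline{\mathbf Q})$ is finite and nonempty. The preimage $U\subset A$ of $\Sigma$ is a union of at most $R$ of the $R$-transforms of $Y$.*
3. *There are subsets $\Sigma_\iota\subset\Sigma$, containing each given point with probability at least $\theta$, such that $\iota\Sigma_\iota$ has length at most $|\Sigma|/Q_0$ modulo $p^n$.*

*Proof.* Put $L=C_1R^{4g+1}\delta$. For large $\delta$ we have $R^2L\le\delta^{1+\varepsilon}$. Since torsion is dense in $B$, the set $S$ of points of $U$ of height at most $1/L$ is dense in $U$. Lemma 2.2 gives $H_S(L)\gg\langle U\rangle_L$.

After applying $\iota$, the quotient map extends to a flat proper homomorphism $f:\mathcal A\to\mathcal A'$. Its geometric fibres are translates of proper group schemes. Their structure sheaves are therefore filtered by those of translates of abelian varieties, and $\mathcal L^L$ has no higher cohomology on them. So $f_*\mathcal L^L$ is locally free and commutes with base change. By Riemann–Roch its rank is at most $\langle U\rangle_L/|\Sigma|$.

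Let $S_\iota\subset S$ be the preimage of $\Sigma_\iota$. Evaluation on $\iota S_\iota$ modulo $p^n$ factors through the sections of $f_*\mathcal L^L$ over the scheme $T$ given by condition 3. Hence $\rho_\iota(S_\iota,L,n)\le\langle U\rangle_L/Q_0$. Since $\log L\ll_\varepsilon n$, Proposition 3.1 bounds $Q_0$ independently of $C$ and $\delta$. Take $Q_0$ larger than this bound. $\square$

In the next two lemmas, $\mathcal K\subset\mathbf C_p$ is a finite extension of the completed maximal unramified extension of $\mathbf Q_p$, and $\mathcal A'$ is an abelian scheme over $O_{\mathcal K}$.

**Lemma 5.2.** *Let $a\in\mathcal A'(O_{\mathcal K}[[t]])$. Let $f\in O[t]$ be monic with all roots in $\mathfrak m$, and let $\eta\ge2^{-n}$ be rational. Let $\mathcal T$ be the set of points congruent modulo $p^\eta$ to some $a(\xi)$, with $\xi\in\mathfrak m$ and $\operatorname{val}f(\xi)\ge\eta$. Then $[p^{4n}]\mathcal T$ has length at most $\deg f$ modulo $p^n$.*

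*Proof.* The function $\psi(y)=\min(2y,y+1)$ is increasing and subadditive on $[0,\infty]$, and its $2n$-th iterate satisfies $\psi^{2n}(\eta)\ge n$. In the formal group, $[p]$ sends a point of valuation $y$ to one of valuation at least $\psi(y)$. So each point of $[p^{4n}]\mathcal T$ is congruent modulo $p^n$ to the corresponding $b(\xi)$, where $b=[p^{4n}]a$.

The morphism $b$ factors through an affine open subset. Let $\varphi$ be a function on that subset, and write $b^*\varphi=\sum c_it^i$. Invariant differentials generate $\Omega^1$, and $[p^{4n}]$ multiplies them by $p^{4n}$. Hence $p^{4n}\mid ic_i$ for all $i$, and so $p^n\mid c_i$ unless $p^{2n}\mid i$. Thus modulo $p^n$ we have $b(t)=b_1(t^{p^{2n}})$ for some $b_1\in\mathcal A'((O_{\mathcal K}/p^n)[[X]])$.

Write $f=\prod(t-\xi_i)$, and put $f_1=\prod(X-\xi_i^{p^{2n}})$. For $\xi,\xi'\in O$ we have $\operatorname{val}(\xi^p-\xi'^p)\ge\psi(\operatorname{val}(\xi-\xi'))$. By subadditivity,
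$$\operatorname{val}f_1(\xi^{p^{2n}})\ge\psi^{2n}(\operatorname{val}f(\xi))\ge n.$$
Take $T=\operatorname{Spec}(O/p^n)[X]/(f_1)$. Since $X$ is nilpotent on $T$, the point $b_1$ defines the required morphism. $\square$

We write $\mathfrak D$ for the different. A totally ramified extension of degree $m$ satisfies the standard bound
$$\operatorname{val}\mathfrak D\le1+\operatorname{val}(m).\tag{6}$$

**Lemma 5.3.** *Let $z\in\mathcal A'(\overline{\mathcal K})$, and let $\Omega$ be its Galois orbit over $\mathcal K$.*

*(a) Let $j\ge0$ be an integer with $\operatorname{val}\mathfrak D_{\mathcal K(z)/\mathcal K}\ge j+2$ and $2^n\ge p^j$. Then $[p^{4n}]\Omega$ has length at most $|\Omega|/p^j$ modulo $p^n$.*

*(b) Let $\phi\in\operatorname{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ preserve $\mathcal K$ and induce $x\mapsto x^q$ on the residue field. Suppose that $\mathcal A'$ descends to the integers of a finite extension of $\mathbf Q_p$ in $\mathcal K$ that is fixed pointwise by $\phi$. Suppose also that the $q$-Frobenius of its reduction is $[\pi]$, with $\pi\in\mathbf Z$. If $2^n$ is at least the absolute ramification index of $\mathcal K$, then $\bigcup_{i\ge0}[p^{4n}\pi^i]\phi^{-i}\Omega$ has length at most $|\Omega|$ modulo $p^n$.*

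*Proof.* Put $e=|\Omega|$, and let $t_1,\dots,t_e$ be the conjugates of a uniformizer $t_1$ of $\mathcal K(z)$. The map $O_{\mathcal K}[[t]]\to O_{\mathcal K(z)}$, $t\mapsto t_1$, is surjective. By smoothness, $z$ lifts to some $a\in\mathcal A'(O_{\mathcal K}[[t]])$. Then $\Omega=\{a(t_l)\}_l$.

(a) Choose $y>0$ with $\sum_{l=1}^e\min(y,\operatorname{val}(t_1-t_l))=1$. The relation $\operatorname{val}(t_i-t_l)\ge y$ partitions the conjugates into blocks of equal size $m$. The stabilizer of the block of $t_1$ defines a subfield $\mathcal K_1$ with $[\mathcal K(z):\mathcal K_1]=m$. By (6),
$$j+2\le\sum_{l\ne1}\operatorname{val}(t_1-t_l)\le1+\operatorname{val}\mathfrak D_{\mathcal K(z)/\mathcal K_1}\le2+\operatorname{val}(m).$$
So $p^j\mid m$. Choose $m/p^j$ elements of each block, and let $f$ be the monic polynomial with these roots. The quantity $\min(y,\operatorname{val}(t_i-t_l))$ depends only on the blocks of $t_i$ and $t_l$. Hence $\operatorname{val}f(t_i)\ge p^{-j}$ for all $i$. Apply Lemma 5.2.

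(b) Let $\varpi$ be a uniformizer of $\mathcal K$. Modulo $\varpi$, the map $[\pi]$ raises affine coordinates to the $q$-th power. Also $\phi^{-1}(c)^q\equiv c$ for $c\in O_{\mathcal K}$. Therefore
$$[\pi^i]\phi^{-i}a(t_l)\equiv a\big((\phi^{-i}t_l)^{q^i}\big)\pmod\varpi.$$
Apply Lemma 5.2 with $f=t^e$ and $\eta=\operatorname{val}\varpi$. $\square$

## 6. The Galois group of $F$

Assume now the hypothesis of Theorem A. Enlarge $K$ so that $A$ has good reduction at $v$, the Frobenius of the reduction is multiplication by a power $\pi_0$ of $p$, and $A[p^2]\subset A(K)$. Let $e_v$ be the absolute ramification index of $v$.

Put $F=K^{\rm ab}(A_{\rm tors})$, $G_F=\operatorname{Gal}(\overline{\mathbf Q}/F)$ and $\Gamma=\operatorname{Gal}(F/K)$. The group $\Gamma$ acts on $G_F$-stable sets. Each $\iota$ determines a decomposition group $D_\iota\subset\operatorname{Gal}(\overline{\mathbf Q}/K)$, with ramification groups $I_\iota^u$ in the upper numbering. Let $G^u$ be the closed normal subgroup of $\Gamma$ generated by the images of all the $I_\iota^u$. Let $K_u$ be its fixed field.

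**Lemma 6.1.** *There are integers $u_0,C_0$ such that the following hold for all integers $u\ge u_0$.*

*(a) $G^u$ is a pro-$p$ group with at most $C_0$ generators, and it acts trivially on prime-to-$p$ torsion. We have $[G^u:G^{u+1}]\le C_0$ and $\bigcap_u G^u=1$. The extension $K_u/K$ has finite ramification index at $v$.*

*(b) $G^u$ contains an element that is central in $\Gamma$ and acts on $T_pA$ as a scalar different from $1$.*

*(c) There are powers $q,\pi>1$ of $p$ and a central element $\Phi\in\Gamma$ with the following properties. The $q$-Frobenius of the reduction of $A$ is $[\pi]$. The element $\Phi$ acts trivially on $T_pA$. For every $\iota$, it lifts to an element of $D_\iota$ inducing $x\mapsto x^q$ on the residue field.*

*Proof.* The group $\Gamma$ embeds in $\prod_\ell\operatorname{GL}(T_\ell A)\times\operatorname{Gal}(K^{\rm ab}/K)$.

(a) By good reduction and class field theory, $G^0$ embeds in the product of $\operatorname{GL}(T_pA)$ and a quotient of $O_{K_v}^\times$. So it is a compact $p$-adic Lie group, and its closed subgroups have boundedly many generators [DDMS].

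Let $\mathfrak i$ be a lattice in the Lie algebra of the image of one inertia group. By Sen's theorem [S1], there is $c$ such that, for large $u$, the image of $I_\iota^u$ lies between $\exp(p^{\lfloor u/e_v\rfloor+c}\mathfrak i)$ and $\exp(p^{\lfloor u/e_v\rfloor-c}\mathfrak i)$. The $\Gamma$-conjugates of $\mathfrak i$ span a lattice $\mathfrak g$ in a Lie ideal. For large $m$, the group $\exp(p^m\mathfrak g)$ is uniform, with Frattini quotient $\mathfrak g/p\mathfrak g$. It is therefore generated by the conjugates of $\exp(p^m\mathfrak i)$. So $G^u$ lies between the two groups $\exp(p^{\lfloor u/e_v\rfloor\pm c}\mathfrak g)$, and (a) follows.

(b), (c) Let $H\subset H'\subset\operatorname{GL}(V_pA)$ be the Zariski closures of the images of inertia and of $D_\iota$. Since $V_pA$ is Hodge–Tate, the image of inertia is open in $H(\mathbf Q_p)$ [S2, Se].

The representation $V_pA$ is crystalline. On $D_{\rm cris}$ of the tensor space $(V_pA)^{\otimes a}\otimes(V_pA^\vee)^{\otimes b}$, the linearized Frobenius is the scalar $\pi_0^{b-a}$. So tensor spaces of different weights $a-b$ have no common nonzero subquotient. Every $D_\iota$-stable subspace of a sum of tensor spaces is therefore graded by weight. By Chevalley's theorem, $H'$ contains the scalars.

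Let $W$ be a faithful representation of $H'/H$. It is unramified, so it has slope zero and hence weight zero. The linearized Frobenius on $D_{\rm cris}(W)$ is thus trivial. For an unramified representation this operator is induced by the inverse of the Galois Frobenius. So $W$ is trivial, and $H=H'$.

Consequently some element of inertia acts on $T_pA$ as a scalar of infinite order. Its image in $\Gamma$ is central, and a power of it lies in $G^u$. This proves (b).

Also, on $T_pA$ the image of inertia has finite index in that of $D_\iota$. So some positive power of a Frobenius lift, multiplied by an element of inertia, acts trivially on $T_pA$. It acts on every other $T_\ell A$ by a power of $\pi_0$. Its image $\Phi$ is therefore central, and by conjugation it lifts to every $D_\iota$. $\square$

Let $z$ be an element of a discrete $\operatorname{Gal}(\overline{\mathbf Q}/K)$-set. Its **level** is the least integer $r\ge u_0$ such that $G^r$ stabilizes the orbit $G_Fz$. Conjugate elements have the same level. Put $\theta_0=2^{-C_0}$.

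**Lemma 6.2.** *(a) If $z$ has level $r>u_0$, then $I_\iota^{r-1}$ moves $z$ with probability at least $\theta_0$.*

*(b) Let $\mathcal K\subset E$ be finite extensions of the completed maximal unramified extension $\breve K_v$ of $K_v$, and let $0\le s<u$. If $I^s$ fixes $\mathcal K$ and $I^u$ does not fix $E$, then $\operatorname{val}\mathfrak D_{E/\mathcal K}\ge(u-s)/(2e_v)$.*

*(c) If $I_\iota^u$ moves $z$ and $0\le s<u$, then $|I_\iota^sz|\ge p^{(u-s)/(2e_v)-1}$.*

*Proof.* (a) The images of the $I_\iota^{r-1}$ in $G^{r-1}/G^r$ form one $\Gamma$-conjugacy class of at most $2^{C_0}$ subgroups, all equally likely. They generate this quotient, so one of them does not stabilize $G_Fz$.

(b) Let $n_E(y)$ be the common size of the $I^y$-orbits on the embeddings of $E$. By [CG, Lemma 2.1],
$$\operatorname{val}\mathfrak D_{E/\breve K_v}=e_v^{-1}\int_{-1}^\infty\big(1-n_E(y)^{-1}\big)\,dy.$$
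Subtract the same formula for $\mathcal K$. The resulting integrand is nonnegative, and it is at least $1/2$ on $[s,u]$.

(c) Apply (b) and (6) to the field of definition of $z$ over $\breve K_v$ and its subfield fixed by $I^s$. $\square$

Next let $A_1$ be a quotient of a power of $A$ by an abelian subvariety, and let $g_1=\dim A_1$. For a finite set $Z\subset A_1(\overline{\mathbf Q})$, put
$$M(Z)=\{\tau\in A_1[p^\infty]:Z+\tau=Z\}.$$

**Lemma 6.3.** *Let $s\ge u_0$.*

*(a) Let $Z$ be a $G_F$-orbit. If $\sigma\in G^s$ stabilizes its image in $A_1(\overline{\mathbf Q})\otimes\mathbf Q$, then $\sigma Z=Z+\tau$ for some $\tau\in A_1[p^\infty]$.*

*(b) Let $M\subset A_1[p^\infty]$ be a finite subgroup with at most $\nu$ conjugates under $G^s$. Then $M$ has index $O_{\nu,g_1}(1)$ in the sum of these conjugates.*

*(c) Let $Z$ be an orbit of $G_F\times M_0$, where $M_0\subset A_1[p^\infty]$ is a finite subgroup. Suppose that $Z$ has at most $\nu$ conjugates under $G^s$, and let $\Omega$ be their union. Let $M^+$ be the group generated by $(\Omega-\Omega)\cap A_1[p^\infty]$. Then $M^+$ is $G^s$-stable, and $[M^+:M(Z)]=O_{\nu,g_1}(1)$. Multiplication by any power of $p$ is injective on the image of $\Omega$ in $A_1/M^+$.*

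*Proof.* (a) All torsion is $F$-rational, so $\sigma Z=Z+\tau$ for some torsion point $\tau$. Some power $\sigma^{p^a}$ stabilizes $Z$, and $\sigma$ fixes the prime-to-$p$ part $\tau'$ of $\tau$. So $p^a\tau'$ stabilizes $Z$, and hence so does $\tau'$.

(b) There is a power $m$ of $p$, bounded in terms of $\nu$, such that $\sigma^mM=M$ for all $\sigma\in G^s$. Write $M=\Lambda/T_pA_1$. Since $\sigma\equiv1\pmod{p^2}$, we have $\sigma^m=1+mp^2y$ with $y\in\operatorname{End}(T_pA_1)$. The binomial series for $(1+mp^2y)^{1/m}$ and the Cayley–Hamilton theorem give $\sigma\in\sum_{i<2g_1}\mathbf Z_py^i$. As $mp^2y\Lambda\subset\Lambda$, we obtain $(mp^2)^{2g_1}\sigma M\subset M$.

(c) Put $M_1=\sum_{\sigma\in G^s}\sigma M(Z)$ and $Z_1=Z+M_1$. Any $p$-power torsion difference of two points of $Z$ lies in $M(Z)$, so $M(Z_1)=M_1$. Choose a bounded power $m$ of $p$ with $\sigma^mZ=Z$ for all $\sigma\in G^s$.

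If $\tau\in(\sigma Z-Z)\cap A_1[p^\infty]$, then $\sigma Z_1=Z_1+\tau$. Iterating gives $(1+\sigma+\dots+\sigma^{m-1})\tau\in M_1$. This operator has determinant $m^{2g_1}$ times a unit, so $m^{2g_1}\tau\in M_1$. Conjugates of such points $\tau$ generate $M^+$. Hence $m^{2g_1}M^+\subset M_1$, and (b) bounds the index. The other assertions follow from the definition of $M^+$. $\square$

## 7. Proof of Theorem A

**Proposition 7.1.** *Let $0<\varepsilon<1$, and let $\delta$ be large in terms of $A,K,\mathcal L,\varepsilon$. Let $B$ be an abelian subvariety. Suppose that $Y=G_FP+B$ is $\delta$-isolated and that $\hat h(P)\le\delta^{-1-3\varepsilon}$. Then $P$ is torsion modulo $B$.*

This implies Theorem A. Indeed, run the argument leading to (5), with $C$ large in terms of $\varepsilon$, under the assumption $\mu(V)<\delta_1^{-1-3\varepsilon}$. Choose $P\in V$ of height at most $\delta_1^{-1-3\varepsilon}$. Then $Y=G_FP+B$, and the proposition shows that the coset in (5) is a torsion coset. Renaming $\varepsilon$ gives the theorem.

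We now prove the proposition. Put $A_1=A/B$ and $\mathcal W=A_1(\overline{\mathbf Q})\otimes\mathbf Q$. Let $z\in A_1(\overline{\mathbf Q})$ and $\bar z\in\mathcal W$ be the images of $P$, and suppose that $\bar z\ne0$. Put $Z=G_Fz$ and $M=M(Z)$. Let $r_1$ be the level of $\bar z$. By Lemma 6.3(a), the group $M$ is $G^{r_1}$-stable, and the formula
$$\sigma Z=Z+c(\sigma)$$
defines a continuous cocycle $c:G^{r_1}\to A_1[p^\infty]/M$.

We fix constants in the following order.

- $C_2$ bounds the number of automorphisms of any abelian group of order at most $p^{4gC_0}$.
- $d_1=\lceil3gC_2/\varepsilon\rceil$, $d_2=4gd_1$ and $\theta_1=\theta_0/(2d_1)$.
- $j_1$ is an integer with $p^{j_1/(2e_v)-1}>3^{d_2^2}$.
- $k$ is such that $k$ independent trials, each with success probability $\theta_1/(4d_2)$, give more than $d_2$ successes with probability at least $1/2$.
- $j$ is an integer with $p^j\ge Q_0(A^k,\varepsilon/2,\theta_1/4)$.
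- $j_2=j_1+1+2e_v(j+2)$ and $r_*=u_0+j_2$.

From here on, implied constants and the word "bounded" may depend on $\varepsilon$, but not on $P$, $B$ or $\delta$.

### 7.1. The case $r_1\le r_*$

Put $s=r_*$. By Lemma 6.1(b), fix a central $\gamma\in G^s$ acting on $T_pA$ by a scalar $a\ne1$. Multiplication by $a-1$ is surjective on $A_1[p^\infty]$. So after translating $P$ by a torsion point, we may assume $\gamma Z=Z$.

Centrality now gives $(a-1)c(\sigma)=0$ for all $\sigma\in G^s$. Hence $Z$ has boundedly many $G^s$-conjugates. Take $M^+$ and $\Omega$ as in Lemma 6.3(c). Let $A'=A_1/M^+$, and let $\Omega'$ be the image of $\Omega$ in $A'$. The variety $A'$ is defined over a number field contained in $K_s$ and fixed by $\Phi$.

Take $Q_0$ and $n$ from Proposition 5.1 with $\theta=1$, and put
$$\Sigma=\bigcup_{0\le i<Q_0}[p^{4n}\pi^i]\Phi^{-i}\Omega'.$$
Each piece has $|\Omega'|$ elements. The pieces are disjoint, because $\bar z\neq0$ and so a Galois-invariant Néron–Tate height on $\mathcal W$ takes a different value on each. Thus $|\Sigma|=Q_0|\Omega'|$.

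For any $\iota$, let $\mathcal K=\iota(K_s)\breve K_v$. This field has bounded ramification index. Apply Lemma 5.3(b) to each $\mathcal K$-orbit in $\iota\Omega'$, using a lift of $\Phi$. It shows that $\iota\Sigma$ has length at most $|\Omega'|=|\Sigma|/Q_0$ modulo $p^n$.

Finally, for any $m$, the set $[m]Z+M^+$ is a union of at most
$$[M^+:mM]\le[M^+:M]\,m^{2g}\tag{7}$$
torsion translates of $[m]Z$. So condition 2 of Proposition 5.1 holds with bounded $C$. All three conditions of that proposition hold, which is a contradiction.

### 7.2. The case $r_1>r_*$

Let $\beta(u)$ be the probability that $I_\iota^u$ moves $\bar z$. It is the same for every conjugate of $\bar z$, and it vanishes for large $u$. Let $u_*$ be the largest integer with $\beta(u_*)\ge\theta_1$. By Lemma 6.2(a), $u_*\ge r_1-1$. Put
$$s_1=r_1-1-j_1\ge u_0,\qquad J_\iota=I_\iota^{u_*-j_1}\subset\operatorname{Gal}(\overline{\mathbf Q}/K_{s_1}).$$

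**Step 1: choosing conjugates.** We claim that there are $K_{s_1}$-conjugates $P_1,\dots,P_k$ of $P$ whose classes $\bar z_i\in\mathcal W$ satisfy
$$\operatorname{Prob}_\iota\big(\bar z_1,\dots,\bar z_k\text{ span a space of dimension}>d_2\text{ in }\mathcal W/\mathcal W^{J_\iota}\big)\ge\theta_1/4.\tag{8}$$

Since $\beta(u_*)\ge\theta_1$, with probability at least $\theta_1/2$ the group $I_\iota^{u_*}$ moves at least a proportion $\theta_1/2$ of the $K_{s_1}$-conjugates of $\bar z$. Fix such an $\iota$, and write $J=J_\iota$. By Lemma 6.2(c), each moved conjugate has a $J$-orbit of size greater than $3^{d_2^2}$. Averaging over $J$ shows that this orbit maps injectively to $\mathcal W/\mathcal W^J$. Call its image $\mathcal O$.

A subspace of dimension at most $d_2$ misses at least a proportion $1/(2d_2)$ of $\mathcal O$. Suppose not, and let $W_0$ be the span of the points of $\mathcal O$ in that subspace. Choose a basis of $W_0$ from $\mathcal O$. More than half of $J$ sends this whole basis into $W_0$, so $W_0$ is $J$-stable and contains $\mathcal O$. But by Minkowski's lemma, a finite subgroup of $\operatorname{GL}(W_0)$ has order at most $3^{d_2^2}$. This is a contradiction.

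So a uniformly random conjugate avoids any given subspace of dimension at most $d_2$ with probability at least $\theta_1/(4d_2)$. By the choice of $k$, independent random conjugates $\bar z_1,\dots,\bar z_k$ span dimension greater than $d_2$ with probability at least $1/2$. Fubini's theorem gives a tuple satisfying (8).

**Step 2: making the cocycles agree.** The $p$-group $\mathfrak G=G^{s_1}/G^{r_1}$ has bounded order $m$. Put $M_1=\sum_{\sigma\in\mathfrak G}\sigma M$. By Lemma 6.3(b), the index $[M_1:M]$ is bounded.

The group $\mathfrak G$ acts on $H^1(G^{r_1},A_1[p^\infty]/M_1)$, and $\sigma[c]$ is the class of the cocycle attached to $\sigma Z$. Let $\mathcal H$ be the finite group generated by these classes. A cocycle is determined by its values on $C_0$ generators of $G^{r_1}$, so $\mathcal H$ has at most $2gC_0$ generators. Hence the subgroup of $\mathfrak G$ acting trivially on $\mathcal H/p^2\mathcal H$ has index at most $C_2$.

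This subgroup acts trivially on $m\mathcal H$. Indeed, let one of its elements act on $\mathcal H$ as $1+x$. Then $x^i\mathcal H\subset p^{2(i-1)}x\mathcal H$, and
$$mx=-\sum_{i\ge2}\binom mi x^i.$$
Since $\operatorname{val}\binom mi\ge\operatorname{val}(m)-\operatorname{val}(i)$, we get $mx\mathcal H\subset pmx\mathcal H$. So $mx\mathcal H=0$.

Put $M_2=[m]^{-1}M_1$. It follows that the classes $\sigma[c]$ have at most $C_2$ distinct images in $H^1(G^{r_1},A_1[p^\infty]/M_2)$.

Let $z_i$ be the image of $P_i$ in $A_1$, and put $Z_i=G_Fz_i$. Translating $P_i$ by $p$-power torsion changes the cocycle of $Z_i$ by an arbitrary coboundary, and it preserves (8). So we may assume that the cocycles
$$c_i:G^{r_1}\to A_1[p^\infty]/M_2$$
of the orbits $Z_i$ form at most $C_2$ distinct functions. Define
$$\mathbf D=\{(x_i)\in A^k:x_i=x_l\text{ whenever }c_i=c_l\}.$$
This abelian subvariety has dimension at most $gC_2$.

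**Step 3: a union of cosets in $A^k$.** Put $\mathbf z=(z_i)$, and let $r\ge r_1$ be the level of its class $\bar{\mathbf z}\in\mathcal W^k$. Let $\mathbf X$ be the sum of $\mathbf D$ and the preimage in $A^k$ of $G_F\mathbf z+M_2^k$.

The set $\mathbf X$ is $G^r$-stable. Indeed, by Lemma 6.3(a), each $\sigma\in G^r$ translates $G_F\mathbf z$ by a $p$-power torsion point. That point is congruent to $(c_i(\sigma))_i$ modulo $M_2^k$, so it lies in the sum of $M_2^k$ and the image of $\mathbf D$.

Points of height at most $k\delta^{-1-3\varepsilon}$ are dense in $\mathbf X$. Apply Proposition 4.2 in $A^k$, with $\delta_0=\lceil\delta^{1+\varepsilon}\rceil$ and a finite $p$-subgroup lifting $M_2^k$. We obtain an abelian subvariety $\mathbf B\supset B^k+\mathbf D$ and a $\delta'$-isolated union of cosets $\mathbf Y=\mathbf X+\mathbf B$, with
$$\delta^{1+\varepsilon}\le\delta'\le\delta^{1+\varepsilon}(\log\delta)^{O(1)},\qquad\langle\mathbf Y\rangle_{\delta'}\ll\langle\mathbf X\rangle_{\delta'}.$$
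The set $\mathbf Y$ is $G^r$-stable. For large $\delta$, each of its components contains a point of height at most $\delta'^{-1-\varepsilon/2}$.

We claim that $\mathbf B_1=\mathbf B/B^k$ satisfies
$$\dim\mathbf B_1\le d_1.\tag{9}$$
Let $\mathbf X_0\subset\mathbf X$ be the preimage of $G_F\mathbf z+\prod_iM(Z_i)$. It is a union of components of a product of translated conjugates of $Y$, so it is $\delta$-isolated. The set $\mathbf X$ is a union of boundedly many translates of $\mathbf X_0+\mathbf D$. Since $\mathbf D$ has bounded degree, $\deg\mathbf X\ll\deg\mathbf X_0$. Put $b=k\dim B$ and $d=\dim\mathbf B$. Lemma 2.1 gives
$$\deg(\mathbf X_0)\,\delta^b\ll H_{\mathbf X_0}(\delta)\ll\langle\mathbf Y\rangle_\delta=(\delta/\delta')^d\langle\mathbf Y\rangle_{\delta'}\ll(\delta/\delta')^d\deg(\mathbf X_0)\,\delta'^{\,b+gC_2}.$$
So $\delta^{\varepsilon(d-b)}\ll\delta^{2gC_2}$, which proves (9) for large $\delta$.

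**Step 4: ramification survives modulo $\mathbf B$.** Put $A_2=A^k/\mathbf B$. Let $\bar y$ be the image of $\bar{\mathbf z}$ in $A_2(\overline{\mathbf Q})\otimes\mathbf Q$. We claim that
$$\operatorname{Prob}_\iota\big(I_\iota^{r-1-j_1}\text{ moves }\bar y\big)\ge\theta_1/4.\tag{10}$$
Write $\operatorname{av}_J$ for averaging over a closed subgroup $J$. If $J$ fixes $\bar y$, then
$$\bar{\mathbf z}-\operatorname{av}_J\bar{\mathbf z}\in\mathbf B_1(\overline{\mathbf Q})\otimes\mathbf Q.\tag{11}$$

Suppose first that $r-1\le u_*$, so that $J_\iota\subset I_\iota^{r-1-j_1}$. The $k$ coordinates of an element of $\mathbf B_1(\overline{\mathbf Q})\otimes\mathbf Q$ span a space of dimension at most
$$\operatorname{rank}\operatorname{Hom}(\mathbf B_1,A_1)\le4gd_1=d_2.$$
So (11) fails for $J=J_\iota$ whenever the event in (8) occurs. This gives (10).

Suppose next that $r-1>u_*$, so that $\beta(r-1)<\theta_1$. By (9), we can choose at most $d_1$ coordinates such that the projection of $\mathbf B_1$ to them has finite kernel. By Lemma 6.2(a), with probability at least $\theta_0-d_1\theta_1=\theta_0/2$, the group $J=I_\iota^{r-1}$ moves $\bar{\mathbf z}$ but fixes its chosen coordinates. The vector in (11) is then nonzero and vanishes in those coordinates, so (11) fails. This again gives (10).

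**Step 5: conclusion.** Put $s=r-j_2\ge u_0$. The image of $\mathbf Y$ in $A_2$ is an orbit of the product of $G_F$ with a finite $p$-group. It is $G^r$-stable, so it has at most $C_0^{j_2}$ conjugates under $G^s$. Apply Lemma 6.3(c) to it, obtaining $\Omega$ and $M^+$. The variety $A'=A_2/M^+$ is defined over $K_s$. The image $\Omega'$ of $\Omega$ in $A'$ is the $K_s$-orbit of the image of $(P_1,\dots,P_k)$.

Take $n$ as in Proposition 5.1 for $(A^k,\varepsilon/2,\delta')$, and put $\Sigma=[p^{4n}]\Omega'$. Then $|\Sigma|=|\Omega'|$. Condition 1 of that proposition holds for $\mathbf Y$ by Step 3. Condition 2 holds with bounded $C$, by the count (7) with $gk$ in place of $g$.

Let $\Omega'_\iota$ be the set of points of $\Omega'$ moved by $I_\iota^{r-1-j_1}$, and put $\Sigma_\iota=[p^{4n}]\Omega'_\iota$. By (10), each point of $\Sigma$ lies in $\Sigma_\iota$ with probability at least $\theta_1/4$.

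The field $\mathcal K=\iota(K_s)\breve K_v$ is finite over $\breve K_v$ and is fixed by $I^s$. Ramification groups are normal in inertia, so $\iota\Omega'_\iota$ is a union of $\mathcal K$-orbits. For each of its points $x$, Lemma 6.2(b) gives
$$\operatorname{val}\mathfrak D_{\mathcal K(x)/\mathcal K}\ge\frac{r-1-j_1-s}{2e_v}=j+2.$$
By Lemma 5.3(a), $\iota\Sigma_\iota$ has length at most $|\Sigma|/p^j$ modulo $p^n$. By the choice of $j$, condition 3 holds as well. This contradicts Proposition 5.1, and completes the proofs of Proposition 7.1 and Theorem A. $\square$

### Proof of the Corollary

After enlarging $K$ and applying an isogeny, we may assume that $A$ is a product of simple abelian varieties, with a product polarization. By semisimplicity, we can group the factors as $A=A_I\times A_J$ so that the smallest algebraic subgroup containing $P$ maps onto $A_I$ with finite kernel. Then $\dim A_I=g_0$, and the projection $P_I$ generates a dense subgroup of $A_I$.

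The variety $V=\{P_I\}\times A_J$ lies in no proper torsion coset. It satisfies $\mu(V)\le\hat h(P)$ and $\omega_F(V)\ll[F(P):F]^{1/g_0}$. Theorem A gives the result. $\square$
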